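# THE HARRIS–LUCK CRITERION FOR LAYERED ISING MODELS

Claude

*Autonomous unpublished manuscript*

We study the planar Ising model whose couplings form a bounded, stationary and ergodic sequence of layers. A necessary and sufficient condition for Onsager's logarithmic singularity is given, together with the exact amplitude. For layers generated by a primitive substitution we prove Tracy's conjecture on the role of the Pisot property and establish the three regimes predicted by Luck. Bounded fluctuations give a logarithmically divergent specific heat, self-similar marginal fluctuations give an exponent that varies with the couplings, and power-law fluctuations give an infinitely differentiable free energy. The modulation need not be weak. The main tool is the derivative process of a locally stationary recursion.

**1. Introduction.** The specific heat of the planar Ising model diverges logarithmically at the critical temperature (Onsager [15]). Which inhomogeneities preserve this singularity? The standard test case is the layered model, whose couplings change only from row to row. Periodic layers preserve the logarithm (Au-Yang and McCoy [2]), whereas McCoy and Wu [14] argued that independent random layers remove it (cf. [5]). Our subject is the range of aperiodic sequences between these two cases.

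Tracy [19] found that the amplitudes of the periodic approximants of the Fibonacci model have a positive limit. In [20] he conjectured that, for substitution sequences, the Pisot property decides whether the logarithm survives. Luck [13], working with the associated quantum chain, proposed a criterion in terms of the fluctuations of partial sums of the couplings. Bounded fluctuations should give Onsager's singularity, and power-law fluctuations should give finite derivatives of all orders. Logarithmic fluctuations should give a negative specific heat exponent that depends on the couplings.

Renormalization computations of the low-lying spectrum [10, 11] support these predictions. To our knowledge, however, they have not been proved for the free energy of the infinite aperiodic system. The closest rigorous result that we know is due to Gallone and Mastropietro [8]. They prove irrelevance for weak, smooth quasi-periodic modulations with Diophantine frequencies, which need not be layered. That result does not cover strong modulations, substitution sequences, or the marginal and relevant regimes.

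We use an idea of Dahlhaus and Subba Rao [6]. They approximate a time-varying ARCH recursion, in rescaled time, by stationary processes. They then differentiate the stationary solution pathwise in its parameter and control the resulting *derivative process* through Volterra series. Here the recursion is the projective action of the transfer matrices, the parameter is the temperature, and time is rescaled by the wave number. The specific heat turns out to be an integral of expectations involving two derivative processes.

Section 2 defines the model and states the results for general ergodic layers. Substitution sequences are classified in Section 3. The derivative process is constructed in Section 4, and Section 5 finds its limit by a Volterra expansion. Section 6 lists what remains unproved. The Appendix treats the free energy formula, derivatives of higher order and the marginal exponent.

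**2. The layered Ising model.** Consider spins $x_{j,k}=\pm1$, where $1\le j\le n$, $k\in\mathbb Z/N\mathbb Z$ and $N$ is even. The partition function is

$$Z_{n,N}=\sum_x\exp\Big(\beta\sum_{j\le n,\,k}H_jx_{j,k}x_{j,k+1}+\beta\sum_{j<n,\,k}V_jx_{j,k}x_{j+1,k}\Big).$$

ASSUMPTION 1. The sequence $\{(H_j,V_j):j\in\mathbb Z\}$ is stationary and ergodic, with values in a compact subset of $(0,\infty)^2$.

Put $K_j=\beta H_j$, $K_j^*=-\frac12\log\tanh\beta V_j$ and

$$z_j(\beta)=4(K_j^*-K_j),\qquad S_n(\beta)=z_1(\beta)+\dots+z_n(\beta),\qquad S_0=0.$$

A dot denotes differentiation in $\beta$. Since $\dot z_j=-4H_j-4V_j/\sinh2\beta V_j<0$, the function $\mathbb Ez_0(\beta)$ decreases from $\infty$ to $-\infty$. Let $\beta_c$ be its zero, and write

$$t=\beta-\beta_c,\qquad m=\mathbb E\dot z_0(\beta_c).$$

The letters $c$ and $C$ denote positive constants, uniform for $\beta$ in a compact interval.

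The transfer matrices at wave number $\theta$ are

$$A_j=e^{2K_j^*\Sigma(0)}e^{2K_j\Sigma(\pi-\theta)},\qquad \Sigma(\varphi)=\begin{pmatrix}\cos\varphi&\sin\varphi\\ \sin\varphi&-\cos\varphi\end{pmatrix}.\tag{1}$$

They have determinant one, and positive entries for $0<\theta<\pi$. Their Lyapunov exponent is $\gamma(\beta,\theta)=\lim n^{-1}\mathbb E\log\|A_n\cdots A_1\|$. The next proposition collects classical facts; see Appendix A.1.

PROPOSITION 1. *Suppose Assumption 1 holds.*

(i) *The free energy $F(\beta)=\lim_N\lim_n(nN)^{-1}\log Z_{n,N}$ exists almost surely, and*

$$F(\beta)=\frac12\mathbb E\log(2\sinh2\beta V_0)+\frac1{2\pi}\int_0^\pi\gamma(\beta,\theta)\,d\theta.\tag{2}$$

(ii) *The function $\gamma$ is real analytic on $(0,\infty)\times(0,\pi]$. If $|S_n(\beta)|\ge cn-C$ almost surely for all $n$, then $\gamma$ is also analytic at $(\beta,0)$, and $F$ is analytic at $\beta$.*

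The specific heat is $\beta^2F''(\beta)$. The survival of the logarithm is decided by the following condition.

(C) There is a stationary process $\{u_j\}$, with $u_j$ a fixed measurable function of the couplings shifted by $j$, such that $z_j(\beta_c)=u_j-u_{j-1}$ and $\mathbb Ee^{|u_0|}<\infty$.

If (C) holds we set, at $\beta=\beta_c$,

$$\xi_j^\pm=\sinh(2K_j)\,e^{\pm(2K_j-u_{j-1})},\qquad w=(\mathbb E\xi_0^+\,\mathbb E\xi_0^-)^{1/2}.\tag{3}$$

By ergodicity $u_j$ is unique up to an additive constant, which does not affect $w$. If (C) fails we set $w=\infty$.

THEOREM 1. *Suppose Assumption 1 holds. Then $F$ is continuously differentiable, and the following statements hold as $t\to0$.*

(i) *We have*

$$F'(\beta_c+t)-F'(\beta_c)=\Big(\frac{m^2}{8\pi w}+o(1)\Big)\,t\log\frac1{|t|}.$$

*Thus the amplitude of Onsager's singularity is positive if and only if* (C) *holds.*

(ii) *If $|S_n(\beta_c)|\le C$ almost surely for all $n$, then $w<\infty$, $F$ is analytic off $\beta_c$, and*

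$$F''(\beta_c+t)\sim\frac{m^2}{8\pi w}\log\frac1{|t|}.\tag{4}$$

Larger fluctuations make $F$ smoother. We measure them by

$$\tau_n(\beta)=\Big(\sum_{i=0}^{n-1}e^{S_i}\sum_{i=0}^{n-1}e^{-S_i}\Big)^{1/2}\ge n.\tag{5}$$

Quantities of this kind serve in [11] to estimate the inverse gap of a finite chain. We write $C^\nu$ for the Hölder class of order $\nu$.

THEOREM 2. *Suppose Assumption 1 holds. Let $I\subset(0,\infty)$ be a compact interval and put $\Delta_n=\sup_{\beta\in I}\mathbb E[1/\tau_n(\beta)]$.*

(i) *If $\Delta_n\le Cn^{-\zeta}$, then $F\in C^\nu(I)$ for every $\nu<1+\zeta$.*

(ii) *If $\Delta_n\le C\exp(-cn^\omega)$ with $\omega>0$, then $F\in C^\infty(I)$, and $\sup_I|F^{(r)}|\le C^{r+1}(r!)^{1+1/\omega}$ for all $r$.*

Theorem 1 is proved in Section 5 and Theorem 2 in Appendix A.2.

REMARK 1. (i) For $H_j=V_j=1$ we have $m=-8$ and $w=1$, which gives Onsager's amplitude $8/\pi$. In general $1/w$ plays the role of the fermion velocity in Luck's prediction for the amplitude.

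(ii) Let the couplings be $C^\infty$ functions of a Diophantine rotation of a torus. Fourier series give a bounded solution $u_j$ in (C). Hence (4) holds for every strength of the modulation.

(iii) Let $H_j$ be constant. Let $V_j$ take two distinct values according to whether $x+j\alpha$ lies in $[0,\ell)$ modulo one, where $\alpha$ is any irrational. If $\ell\in\mathbb Z+\alpha\mathbb Z$, the sums $S_n(\beta_c)$ telescope and (4) holds. Otherwise the amplitude is zero. Indeed, as in [7], exponentiating a multiple of $u_j$ would show that $e^{2\pi i\ell}$ is an eigenvalue of the rotation.

(iv) Bounded fluctuations are not necessary for a positive amplitude. Let $\{N_j\}$ be a stationary irreducible birth and death chain with $\mathbb P(N_0=k)=(1-q)q^k$. Take $H_j$ large and constant, and choose $V_j$ so that $z_j(1)=b(N_j-N_{j-1})$, where $b>0$. The fluctuations are unbounded for every $b$, but the amplitude is positive exactly when $qe^b<1$.

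**3. Substitution sequences.** Let $\sigma$ be a substitution on a finite alphabet $\mathcal A$ with at least two letters. Let $M_{ab}$ be the number of occurrences of $b$ in $\sigma a$. A word is *admissible* if it is a factor of some $\sigma^ja$.

ASSUMPTION 2. The matrix $M$ is primitive. Each letter $a$ carries couplings $(H_a,V_a)\in(0,\infty)^2$, and the layers are distributed according to the unique invariant probability measure of the subshift of $\sigma$.

We refer to [16] for unique ergodicity. Let $\Lambda>1$ be the Perron eigenvalue of $M$ and $f$ the vector of letter frequencies. Then $fM=\Lambda f$ and $|\sigma^ja|\asymp\Lambda^j$.

For $z\in\mathbb R^{\mathcal A}$, write $z[\mathbf x]$ for the sum of $z$ over the letters of a word $\mathbf x$. Thus $z[\sigma^ja]=(M^jz)_a$. Let $\mathcal B$ be the space of vectors whose sums over admissible words are bounded. It is $M$-invariant, and

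$$\{z:M^jz\to0\}\subset\mathcal B\subset f^\perp.\tag{6}$$

The first inclusion holds because every admissible word is a concatenation of words $\sigma^ja$, with a bounded number of them for each $j$. See [1] for finer results on these sums.

We also use the seminorm

$$\|z\|_*=\min_{\mu\in\mathbb R^{\mathcal A}}\ \max_{ab\text{ admissible}}|z_a+\mu_b-\mu_a|.$$

Its kernel $\mathcal C$ is spanned by rational vectors, and $\mathcal C\subset\mathcal B$ by telescoping.

Given $z$ and a word $\mathbf x$, let $S_i$ be the sum over the first $i$ letters, and put

$$P_\pm(\mathbf x)=\sum_{0\le i<|\mathbf x|}e^{\pm S_i},\qquad \tau=(P_+P_-)^{1/2},\qquad \mu=\tfrac12\log(P_+/P_-).$$

Since $P_\pm(\mathbf{xy})=P_\pm(\mathbf x)+e^{\pm z[\mathbf x]}P_\pm(\mathbf y)$, we have

$$\tau(\mathbf{xy})^2=\tau(\mathbf x)^2+\tau(\mathbf y)^2+2\tau(\mathbf x)\tau(\mathbf y)\cosh\big(z[\mathbf x]+\mu(\mathbf y)-\mu(\mathbf x)\big).\tag{7}$$

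In particular, $\tau$ is superadditive.

Choose $p$ so that every $\sigma^pa$ contains every admissible word of two letters. For large $n$ there is then an integer $j(n)$, with $\Lambda^{j(n)}\asymp n$, such that every admissible word of length $n$ contains all the words $\sigma^{j(n)}a$. Hence, for these words,

$$\tau(\mathbf x)\ge c\,n\,e_{j(n)},\qquad\text{where } e_j=\Lambda^{-j}\sum_af_a\tau(\sigma^ja).\tag{8}$$

LEMMA 1. *For every $z\in\mathbb R^{\mathcal A}$ the sequence $e_j$ is nondecreasing, and*

$$e_{j+p}\ge\big(1+c\min(1,\|M^jz\|_*^2)\big)e_{j-p}\qquad(j\ge p),$$

*where $c$ depends only on $\sigma$.*

PROOF. Superadditivity gives $\tau(\sigma^{j+1}a)\ge\sum_bM_{ab}\tau(\sigma^jb)$. This proves monotonicity.

By the definition of $\|\cdot\|_*$, there is an admissible word $b_1b_2$ with the following property. For $\mathbf x=\sigma^jb_1$ and $\mathbf y=\sigma^jb_2$, the argument of $\cosh$ in (7) has modulus at least $\|M^jz\|_*$. For these two words (7) yields

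$$\tau(\mathbf{xy})\ge\tau(\mathbf x)+\tau(\mathbf y)+\tfrac16\min(1,\|M^jz\|_*^2)\min(\tau(\mathbf x),\tau(\mathbf y)).$$

The last minimum is at least $\max_b\tau(\sigma^{j-p}b)\ge\Lambda^{j-p}e_{j-p}$. Since $b_1b_2$ occurs in every $\sigma^pa$,

$$\tau(\sigma^{j+p}a)\ge\sum_b(M^p)_{ab}\tau(\sigma^jb)+\tfrac16\min(1,\|M^jz\|_*^2)\Lambda^{j-p}e_{j-p}.$$

Multiply by $\Lambda^{-j-p}f_a$, sum over $a$ and use $e_j\ge e_{j-p}$. $\square$

From now on $z(\beta)\in\mathbb R^{\mathcal A}$ is the vector defined by the couplings. Thus $z(\beta_c)\in f^\perp$.

THEOREM 3. *Suppose Assumption 2 holds. Then $F$ is analytic off $\beta_c$, and we have the following.*

(i) *If $z(\beta_c)\in\mathcal B$, the specific heat diverges logarithmically, as in* (4).

(ii) *If $z(\beta_c)\notin\mathcal B$, then $F''$ exists and is Hölder continuous in a neighborhood of $\beta_c$.*

(iii) *Let $\rho=\lim_j|M^jz(\beta_c)|^{1/j}$. If $\rho>1$, put $\omega=\log\rho/\log\Lambda$. Then $F$ is infinitely differentiable. Near $\beta_c$ it satisfies the bound of Theorem* 2(ii) *with any $\omega'\in(0,\omega)$ in place of $\omega$.*

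PROOF. By unique ergodicity, $S_n(\beta)/n\to f\cdot z(\beta)$ uniformly. The limit is nonzero for $\beta\ne\beta_c$, so Proposition 1(ii) gives analyticity. Part (i) is Theorem 1(ii).

For (ii), let $d$ be the dimension of $\mathbb R^{\mathcal A}/\mathcal B$. By (6), the eigenvalues $\lambda_1,\dots,\lambda_d$ of $M$ on this quotient have modulus at least one. For every $l\ge1$, the Cayley–Hamilton theorem gives $\prod_i(1-\lambda_i^{-l}M^l)=0$ on the quotient. Expanding the product, we find a $j\in\{l,2l,\dots,dl\}$ with

$$\operatorname{dist}(M^jz(\beta),\mathcal B)\ge2^{-d}\operatorname{dist}(z(\beta),\mathcal B).$$

For $\beta$ near $\beta_c$ the right side is bounded below. Since $\mathcal C\subset\mathcal B$, it follows that $\|M^jz(\beta)\|_*\ge c$.

Each $j$ arises from at most $d$ values of $l$. Hence there are at least $\lfloor J/d\rfloor/d$ such indices $j\le J$. Among them we can select $cJ-C$ indices in $[p,J-p]$ that are at least $2p$ apart. Lemma 1 now gives $e_J\ge ce^{cJ}$. By (8), $\tau_n(\beta)\ge cn^\zeta$ for some $\zeta>1$, uniformly for $\beta$ near $\beta_c$. Theorem 2(i) applies.

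For (iii), consider the spectral projection of $z(\beta)$ corresponding to the eigenvalues of modulus $\rho$. It is bounded away from zero near $\beta_c$. Hence $|M^jz(\beta)|\ge c\Lambda^{j\omega'}$ there. Every admissible word of length $n$ therefore contains a factor whose sum has modulus at least $cn^{\omega'}$. Thus $\tau_n(\beta)\ge c\exp(cn^{\omega'})$, and Theorem 2(ii) applies. $\square$

The first part of the next corollary settles Tracy's conjecture.

COROLLARY 1. *Suppose Assumption 2 holds.*

(i) *Let the characteristic polynomial of $M$ be irreducible over $\mathbb Q$. If $\Lambda$ is a Pisot number, then* (4) *holds for all couplings. If it is not, then for every $(H_a)$ and Lebesgue almost every $(V_a)$ the specific heat is bounded near $\beta_c$.*

(ii) *Let $\mathcal A$ have two letters, let the subshift be aperiodic, and let $z(\beta_c)\ne0$. Write $\Lambda'$ for the second eigenvalue of $M$. The specific heat diverges logarithmically if $|\Lambda'|<1$. It is Hölder continuous near $\beta_c$ if $|\Lambda'|=1$, and infinitely differentiable if $|\Lambda'|>1$.*

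PROOF. We first show that $\mathcal C=\{0\}$ in both cases. In (i), the rational vectors in $f^\perp$ form a proper $M$-invariant subspace of $\mathbb Q^{\mathcal A}$, which must be zero. In (ii), some word $aa$ is admissible. A vector of $\mathcal C$ then vanishes at $a$ and is orthogonal to $f$, so it is zero.

If $z\in\mathcal B$, then $e_j$ is bounded, and Lemma 1 gives $\|M^jz\|_*\to0$. As $\|\cdot\|_*$ is now a norm, the first inclusion in (6) is an equality. Part (ii) and the Pisot case of (i) follow from Theorem 3.

If $\Lambda$ is not a Pisot number, then $\dim\mathcal B\le|\mathcal A|-2$. For fixed $(H_a)$, the vector $(V_a)$ is a smooth function of $(\beta_c,z(\beta_c))$. The vectors with $z(\beta_c)\in\mathcal B$ thus lie in a smooth image of an open subset of $(0,\infty)\times\mathcal B$. This image is a null set. $\square$

We now turn to the exponent in the marginal case. Suppose that $z=z(\beta_c)$ satisfies $Mz=z$, after replacing $\sigma$ by a power if necessary. For two letters and $|\Lambda'|=1$, this holds for all couplings. Define primitive matrices

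$$R_\pm(a,b)=\sum_{\sigma a=\mathbf xb\mathbf y}e^{\pm z[\mathbf x]},$$

where the sum runs over the occurrences of $b$ in $\sigma a$. Let $\rho_\pm$ be their Perron eigenvalues, and put

$$\zeta=\frac{\log(\rho_+\rho_-)}{2\log\Lambda}.\tag{9}$$

This is the dynamical exponent found by renormalization in [10, 11]. We have $P_\pm(\sigma^ja)=(R_\pm^j\mathbf 1)_a$, so $e_j\asymp\Lambda^{j(\zeta-1)}$. Lemma 1 shows that $\zeta\ge1$, with equality exactly when $z\in\mathcal B$.

THEOREM 4. *Suppose Assumption 2 holds and $z(\beta_c)=sz^0$, where $s\in\mathbb R$ and $Mz^0=z^0$.*

(i) *Near $\beta_c$ we have $F\in C^\nu$ for every $\nu<1+\zeta$. For every integer $r>1+\zeta$ there are continuous functions $\Psi_\pm$, of period $\log\Lambda$, such that*

$$F^{(r)}(\beta_c\pm t)=t^{1+\zeta-r}\big(\Psi_\pm(\log t)+o(1)\big)\qquad(t\downarrow0).$$

(ii) *There is a locally finite set $\mathcal E\subset\mathbb R$, depending only on $\sigma$ and $z^0$ and not containing zero, with the following property. If $s\notin\mathcal E$, then neither $\Psi_+$ nor $\Psi_-$ vanishes identically, and $F$ is not of class $C^\nu$ near $\beta_c$ for any $\nu>1+\zeta$.*

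The proof is in Appendix A.3.

REMARK 2. (i) The Fibonacci and Thue–Morse models satisfy (4). The two-valued Rudin–Shapiro model with $z(\beta_c)\neq0$ has $\rho=\sqrt2$ and $\omega=1/2$, so its free energy is infinitely differentiable.

(ii) For period doubling, $a\mapsto ab$ and $b\mapsto aa$, we have $z_b=-2z_a$ at $\beta_c$. For $\sigma^2$, all row sums of $R_\pm$ equal $4\cosh^2(z_a/2)$. Outside a locally finite set of values of $z_a$, the specific heat exponent is therefore

$$1-\zeta=-\log_2\cosh(z_a/2).$$

**4. The derivative process.** We return to Assumption 1 and index matrix entries by signs. For $0<\theta\le\pi/2$, formula (1) gives

$$A_j^{++}=e^{z_j/2+O(\theta^2)},\qquad A_j^{--}=e^{-z_j/2+O(\theta^2)},\qquad A_j^{\pm\mp}=e^{\pm2K_j^*}\sinh(2K_j)\sin\theta.\tag{10}$$

The functions $\ell_j^{ik}=\log A_j^{ik}$ are holomorphic in $\beta$ in a fixed complex neighborhood of any compact interval in $(0,\infty)$. Their derivatives there are bounded uniformly in $j$ and $\theta$. The error terms in (10) remain $O(\theta^2)$ after differentiation in $\beta$.

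For a positive matrix $A$ of determinant one, put

$$h_A(x)=\log\frac{A^{++}e^x+A^{+-}}{A^{-+}e^x+A^{--}},\qquad \chi(A)=(A^{+-}A^{-+})^{1/2}.$$

Then $h_{AB}=h_A\circ h_B$. The Cauchy–Schwarz inequality gives Birkhoff's [3] contraction bound

$$h_A'(x)=\frac1{(A^{++}+A^{+-}e^{-x})(A^{--}+A^{-+}e^x)}\le\kappa(A):=e^{-2\operatorname{arsinh}\chi(A)}.\tag{11}$$

Write $\chi_n$ and $\kappa_n$ for the values of $\chi$ and $\kappa$ at $A_n\cdots A_1$.

LEMMA 2. *There is a $\theta_0>0$, uniform for $\beta$ in a compact interval, such that for $\theta\le\theta_0$*

$$\chi_n\ge\sinh(cn\theta),\qquad \chi_n\ge c\,\theta\,\tau_ne^{-Cn\theta^2}.\tag{12}$$

*Moreover,*

$$\int_0^{\theta_0}\kappa_n\,d\theta\le\int_0^{\theta_0}\log(1+\chi_n^{-2})\,d\theta\le\frac C{\tau_n}.\tag{13}$$

PROOF. By the Cauchy–Schwarz inequality,

$$\chi(AB)\ge\chi(B)\sqrt{1+\chi(A)^2}+\chi(A)\sqrt{1+\chi(B)^2}.$$

Thus $\operatorname{arsinh}\chi$ is superadditive. Since $\chi(A_j)\ge c\theta$, the first bound in (12) follows.

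Next, keep only the terms of the product that have exactly one off-diagonal factor. By (10),

$$(A_n\cdots A_1)^{\pm\mp}\ge c\,\theta e^{-Cn\theta^2}e^{\pm S_n/2}\sum_{i<n}e^{\mp S_i}.$$

This gives the second bound.

If $n\theta\le1$, the second bound gives $\chi_n\ge c\theta\tau_n$. If $n\theta\ge1$, take the geometric mean of the two bounds with weights $1/4$ and $3/4$. For small $\theta_0$ this gives $\chi_n\ge c(\theta\tau_n)^{3/4}$. In both cases

$$\chi_n\ge c\min\{\theta\tau_n,(\theta\tau_n)^{3/4}\},$$

and a change of variable proves the last inequality in (13). The first holds because $\kappa_n\le(1+\chi_n^2)^{-1}\le\log(1+\chi_n^{-2})$. $\square$

Consider the forward and backward recursions

$$X_j=h_{A_j}(X_{j-1}),\qquad Y_{j-1}=h_{A_j^T}(Y_j).\tag{14}$$

The first is the usual recursion of the random field Ising chain (cf. [9]). By (11) and (12) both are uniform contractions, and each has a unique bounded stationary solution. Let $\mathsf p$ be the random probability on pairs of signs given by

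$$\mathsf p(i,k)\propto\exp\big(\tfrac12iY_1+\ell_1^{ik}+\tfrac12kX_0\big).$$

The following is the analog of Theorem 4 in [6].

PROPOSITION 2. *Suppose Assumption 1 holds and $0<\theta\le\theta_0$. Then $X_j$ and $Y_j$ are continuously differentiable in $\beta$. The derivative process solves*

$$\dot X_j=h_{A_j}'(X_{j-1})\dot X_{j-1}+\eta_j,\qquad \eta_j=(\partial_\beta h_{A_j})(X_{j-1}),$$

*and is given by*

$$\dot X_0=\sum_{k\ge0}\Pi_k\eta_{-k},\qquad \Pi_0=1,\quad \Pi_k=h'_{A_0\cdots A_{1-k}}(X_{-k}).\tag{15}$$

*The same holds for $Y$, with time reversed and the matrices transposed. Furthermore,*

$$\ddot\gamma=\tfrac12\mathbb E\big[\dot Y_1\operatorname{cov}_{\mathsf p}(\dot\ell_1,i)+\dot X_0\operatorname{cov}_{\mathsf p}(\dot\ell_1,k)\big]+O(1)\tag{16}$$

*uniformly in $\theta$, and*

$$|\dot\gamma|\le C,\qquad|\ddot\gamma|\le C+C\sum_{n\ge1}\mathbb E\kappa_n.\tag{17}$$

PROOF. The function $\partial_\beta h_{A_j}$ is the difference of two convex combinations of the $\dot\ell_j^{ik}$, so it is bounded. Start the recursion from zero at time $-n$. The derivative of its value at time $0$ is the finite version of (15), and the $k$th term is at most $Ce^{-ck\theta}$ in modulus. The values and their derivatives thus converge uniformly in $\beta$ as $n\to\infty$. This proves (15), and $Y$ is treated in the same way.

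The derivative of $n^{-1}\mathbb E\log(\mathbf 1^TA_n\cdots A_1\mathbf 1)$ is an average over $j\le n$. Its $j$th term is the expected mean of $\dot\ell_j$ under the analog of $\mathsf p$ at time $j$, formed from the solutions of (14) started from zero at times $0$ and $n$. By contraction, this average converges uniformly in $\beta$. Hence

$$\dot\gamma=\mathbb E\sum_{i,k}\mathsf p(i,k)\dot\ell_1^{ik}.$$

One more differentiation gives (16). The remainder consists of the mean of $\ddot\ell_1$ and the variance of $\dot\ell_1$ under $\mathsf p$. Finally, (17) follows from (11), (15), stationarity and $\kappa(A^T)=\kappa(A)$. $\square$

**5. Volterra expansions and local stationarity.** We now find the limit of the derivative process as

$$\theta\to0,\qquad t/\theta\to0,\tag{18}$$

and deduce Theorem 1. The first lemma connects (C) with $\tau_n$.

LEMMA 3. *Under Assumption 1, $\tau_n(\beta_c)/n$ converges almost surely to a constant $\bar\tau\in[1,\infty]$. This constant is finite if and only if* (C) *holds.*

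PROOF. Identity (7) holds for arbitrary real sequences. Thus $\tau_n$ is superadditive, and the limit exists by Kingman's theorem [12]. If $z_j=u_j-u_{j-1}$ for a stationary process $u$, the ergodic theorem gives $\bar\tau^2=\mathbb Ee^{u_0}\,\mathbb Ee^{-u_0}$. It remains to construct $u$ when $\bar\tau<\infty$.

We have $\tau_n^2=\sum_{i,k<n}\cosh(S_i-S_k)$. The proportion of pairs with $|S_i-S_k|>R$ is therefore at most $\tau_n^2/(n^2\cosh R)$. This proportion is also bounded by one, so Fatou's lemma gives

$$\limsup_n\sum_{l=1}^{n-1}\frac{2(n-l)}{n^2}\mathbb P(|S_l|>R)\le\frac{\bar\tau^2}{\cosh R}.$$

By stationarity,

$$\mathbb P(|S_k|>2R)\le\mathbb P(|S_l|>R)+\mathbb P(|S_{l+k}|>R).$$

Average over $l$ with the weights above. Their sum tends to one, and a shift by $k$ changes them by $O(k/n)$ in total. We obtain $\mathbb P(|S_k|>2R)\le2\bar\tau^2/\cosh R$ for all $k$. Hence $\{S_k\}$ is bounded in $L^2$.

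We finish with the standard argument of [4]. Let $u_0$ be a weak limit point in $L^2$ of $-n^{-1}\sum_{k=1}^nS_k$, and let $u_j$ be its shifts. Then $u_1-u_0=z_1-\mathbb Ez_1=z_1$. $\square$

When (C) holds, we fix the additive constant in $u$ so that $\mathbb E\xi_0^+=\mathbb E\xi_0^-=w$. The next lemma says that, in the rescaled time $j\theta$, the process $X_j$ is locally approximated by the stationary process $u_j$.

LEMMA 4. *Suppose Assumption 1 and* (C) *hold. Almost surely, in the limit* (18), *we have for every $R$*

$$\max_{|j|\le R/\theta}\big(|X_j-u_j|+|Y_j+u_j|\big)\to0,\qquad \theta\dot X_0\to\frac m{2w},\qquad\theta\dot Y_1\to\frac m{2w}.$$

PROOF. Put $D_j=\operatorname{diag}(e^{u_j/2},e^{-u_j/2})$ and $\hat A_j=D_j^{-1}A_jD_{j-1}$. By (3) and (10), each entry of $\hat A_j$ is $e^{O(|t|+\theta^2)}$ times the corresponding entry of

$$I+\theta\Xi_j,\qquad\Xi_j=\begin{pmatrix}0&\xi_j^+\\ \xi_j^-&0\end{pmatrix}.$$

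Over $O(1/\theta)$ steps these factors multiply to $1+o(1)$. For $s<s'$, the ordered product has the Volterra expansion

$$\prod_{s<j\theta\le s'}(I+\theta\Xi_j)=I+\sum_{k\ge1}\theta^k\sum_{s/\theta<j_1<\dots<j_k\le s'/\theta}\Xi_{j_k}\cdots\Xi_{j_1}.$$

By the ergodic theorem, both measures $\theta\sum_j\xi_j^\pm\delta_{j\theta}$ converge vaguely, almost surely, to $w$ times Lebesgue measure. Each nonzero entry of the $k$th term is the mass of a simplex under a product of these measures with alternating signs. It therefore tends to $(w(s'-s))^k/k!$. It is bounded by $B^k/k!$, where $B$ bounds the combined mass of the two measures on $[s,s']$. Hence

$$\prod_{s<j\theta\le s'}\hat A_j\to\begin{pmatrix}\cosh w(s'-s)&\sinh w(s'-s)\\ \sinh w(s'-s)&\cosh w(s'-s)\end{pmatrix}.\tag{19}$$

The convergence is locally uniform in $(s,s')$, because the entries of the Volterra series are monotone in $s$ and $s'$.

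We have $X_j-u_j=h_{\hat A_j}(X_{j-1}-u_{j-1})$. The map $h$ of the limit matrix in (19) has modulus at most $\log\coth w(s'-s)$. Taking $s$ very negative proves the first assertion for $X$. By (11) and (19), it then follows that $\Pi_k=e^{-2wk\theta}+o(1)$, uniformly for $k\le R/\theta$.

In the two convex combinations that form $\eta_j$, the off-diagonal entries have weights $O(\theta\xi_j^\pm)$ once $|X_{j-1}-u_{j-1}|\le1$. Thus, for $|j|\le R/\theta$,

$$\eta_j=\dot z_j(\beta_c)+O(|t|+\theta^2+\theta\xi_j^++\theta\xi_j^-).$$

The ergodic theorem now gives

$$\theta\sum_{k\le R/\theta}\Pi_k\eta_{-k}\to m\int_0^Re^{-2ws}\,ds.$$

The rest of the series (15), multiplied by $\theta$, is $O(e^{-cR})$. Letting $R\to\infty$ proves the assertion for $\dot X_0$.

Finally, $Y_{j-1}+u_{j-1}=h_{\hat A_j^T}(Y_j+u_j)$, and the limit in (19) is symmetric. The same argument therefore applies to $Y$. $\square$

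PROPOSITION 3. *Under Assumption 1, $\theta\,\ddot\gamma(\beta_c+t,\theta)\to m^2/(4w)$ in the limit* (18).

PROOF. Suppose first that (C) holds. By Lemma 4, $X_0\to u_0$ and $Y_1\to-u_1$. Hence $\mathsf p$ tends to the uniform law on $\{(+,+),(-,-)\}$, and both covariances in (16) tend to $\dot z_1(\beta_c)/2$. The variables $\theta\dot X_0$ and $\theta\dot Y_1$ are uniformly bounded and tend to $m/(2w)$. Bounded convergence gives the limit $m^2/(4w)$.

Suppose now that (C) fails. Fix $s>0$ and let $n=\lceil s/\theta\rceil$. Since $\tau_n(\beta)\ge e^{-Cn|t|}\tau_n(\beta_c)$, Lemma 3 and (12) give $\chi_n\to\infty$ almost surely. Thus $\kappa_n\to0$, while $\kappa_n\le e^{-cs}$. Dominated convergence yields

$$\theta\sum_{n\ge1}\mathbb E\kappa_n=\int_0^\infty\mathbb E\kappa_{\lceil s/\theta\rceil}\,ds\to0,$$

and (17) completes the proof. $\square$

PROOF OF THEOREM 1. Continuous differentiability follows from (2), Proposition 1(ii) and the bound $|\dot\gamma|\le C$.

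Given $\varepsilon>0$, Proposition 3 provides an $R$ such that

$$|\theta\ddot\gamma(\beta_c+t',\theta)-m^2/(4w)|\le\varepsilon\qquad\text{for }|t'|\le|t|,\quad R|t|\le\theta\le1/R.$$

The contribution of this range of $\theta$ to $F'(\beta_c+t)-F'(\beta_c)$ is

$$\Big(\frac{m^2}{8\pi w}+O(\varepsilon)\Big)\,t\log\frac1{R^2|t|}.$$

The range $\theta<R|t|$ contributes $O(R|t|)$ by (17). The rest of (2) is analytic. This proves (i).

For (ii), we have $\tau_n(\beta_c)\le Cn$, so $w<\infty$ by Lemma 3. Since $\dot z_j\le-c$,

$$|S_i(\beta)-S_k(\beta)|\ge c|t||i-k|-C.$$

Proposition 1(ii) shows that, for $t\ne0$, $F$ is analytic and (2) may be differentiated twice under the integral. The same inequality gives $\tau_n(\beta)\ge cne^{c|t|n}$. By (13), (17) and $\kappa_n\le1$,

$$\int_0^{R|t|}|\ddot\gamma|\,d\theta\le C+C\sum_{n\ge1}\min\big(R|t|,n^{-1}e^{-c|t|n}\big)\le CR.$$

The other two ranges are treated as before, and (4) follows. $\square$

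**6. Concluding remarks.** Theorem 1 decides whether Onsager's singularity survives for every bounded ergodic layering. For substitution sequences, Theorem 3 shows that there is no intermediate divergence: the specific heat is either logarithmically divergent or Hölder continuous.

Three points remain unproved. First, in the relevant case Luck also predicts an essential singularity. We obtain upper bounds on all derivatives, but we do not show that $F$ fails to be analytic at $\beta_c$. Second, we do not know whether the set $\mathcal E$ in Theorem 4 is empty. Third, for marginal vectors that are not fixed by a power of $M$, we prove Hölder continuity of the specific heat but do not identify the exponent.

The layered structure enters through (2). The method does not address modulations in both directions, such as those allowed in [8].

## APPENDIX

**A.1. The free energy formula.** We use the following theorem of Ruelle [17]. Fix a homeomorphism of a compact space and an invariant probability measure. Call a continuous $SL_2(\mathbb R)$ cocycle *uniformly hyperbolic* if the norms of its $n$-step products are at least $ce^{cn}$ everywhere. These cocycles form an open set, on which the Lyapunov exponent is real analytic. Cocycles with strictly positive entries belong to this set. Our base space is the support of the law of the layers.

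PROOF OF PROPOSITION 1. In the fermion representation of Schultz, Mattis and Lieb [18], the free boundary vector is the vacuum of the even sector. The row transfer operators factor over the pairs of modes $\pm\theta_l$, where $\theta_l=(2l-1)\pi/N$. Up to scalars, they act on each pair by the two factors in (1). Thus

$$Z_{n,N}=2^N\prod_{j<n}(2\sinh2\beta V_j)^{N/2}\prod_{l=1}^{N/2}\big(e^{2K_n\Sigma(\pi-\theta)}A_{n-1}\cdots A_1\big)^{++}\Big|_{\theta=\theta_l}.\tag{A.1}$$

We prove (ii) first. For $\theta\in[\theta_0,\pi]$, conjugation by a fixed rotation adds $\theta_0/2$ to both angles in (1). They then lie in $(0,\pi)$, so the conjugated matrices are positive. At $\theta=0$ the product is $\operatorname{diag}(e^{S_n/2},e^{-S_n/2})$, and the stated condition gives uniform hyperbolicity. Ruelle's theorem proves the assertions about $\gamma$.

For fixed $\theta_l$, the entries of the product in (A.1) are comparable to its norm. They therefore grow almost surely at the rate $\gamma(\beta,\theta_l)$. Since $\gamma$ is bounded and continuous in $\theta\in(0,\pi]$, the Riemann sums converge, which gives (2). The assertion about $F$ in (ii) follows from the compactness of $[0,\pi]$. $\square$

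**A.2. Derivatives of higher order.** Instead of iterating (15), we split $F$ into terms that depend on windows of length $O(n)$ and apply Cauchy's estimate to each.

PROOF OF THEOREM 2. Let $Z(U)$ be the sum of the entries of a matrix $U$, and put

$$\varphi_n=\mathbb E\log Z(A_n\cdots A_1),\qquad g_n=(\varphi_{2n}-\varphi_n)/n.$$

For real $\beta$, $g_n$ converges boundedly to $\gamma$. Hence

$$F=F_0+\sum_{n=1,2,4,\dots}F_n,\qquad F_n=\frac1{2\pi}\int_0^{\theta_0}(g_{2n}-g_n)\,d\theta,\tag{A.2}$$

where $F_0$ is analytic on $I$. Moreover,

$$2n(g_{2n}-g_n)=(\varphi_{4n}-2\varphi_{3n}+\varphi_{2n})+2(\varphi_{3n}-2\varphi_{2n}+\varphi_n).$$

By stationarity, each bracket is the expectation of $\log Q$, where

$$Q=\frac{Z(U_3U_2U_1)Z(U_2)}{Z(U_3U_2)Z(U_2U_1)}.$$

Here $U_1,U_2,U_3$ are products over consecutive blocks. The outer blocks have length $n$, and the middle block has length $n$ or $2n$.

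Fix $\beta_0\in I$, and let $\chi=\chi(U_2)$ at $\beta_0$. Put $x=U_3^T\mathbf 1$ and $y=U_1\mathbf 1$. Since $\det U_2=1$, the numerator of $Q$ minus its denominator equals

$$(x_+-x_-)(y_+-y_-).$$

At $\beta_0$, the numerator and the denominator are both at least $(x_++x_-)(y_++y_-)\chi^2$. For the denominator, this holds because any row sum of $U_2$ times any column sum is at least $\chi^2$. For the numerator, any entry of $U_2$ times $Z(U_2)$ is at least $\chi^2$. It follows that

$$|\log Q(\beta_0)|\le\log(1+\chi^{-2}).$$

Now let $\beta$ be complex with $|\beta-\beta_0|\le c/n$, where $c$ is small. In a product of at most $4n$ matrices, each monomial changes by a factor within $1/10$ of one. The same is then true of every sum of monomials. Thus $\log Q$ is holomorphic on this disc, and

$$|Q(\beta)-1|\le2\chi^{-2},\qquad|\log Q(\beta)-\log Q(\beta_0)|\le1.$$

Use the first bound if $\chi\ge2$ and the second otherwise. In both cases $|\log Q(\beta)|\le C\log(1+\chi^{-2})$.

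By (13) and $\tau_{2n}\ge\tau_n$, we obtain $|F_n|\le C\Delta_n/n$ on the disc. Cauchy's estimate gives

$$\sup_I|F_n^{(r)}|\le C^{r+1}r!\,n^{r-1}\Delta_n\qquad(r\ge0).$$

In case (i), interpolation bounds the $C^\nu$ norm of $F_n$ by $Cn^{\nu-1-\zeta}$. This is summable in (A.2). In case (ii) we use $\sum_nn^{r-1}e^{-cn^\omega}\le C^{r+1}(r!)^{1/\omega}$. $\square$

**A.3. The marginal exponent.** For a tuple $\mathbf N=(N_a)$ in $SL_2(\mathbb R)$, let $\Gamma(\mathbf N)$ be its Lyapunov exponent over the subshift. Write $N(\mathbf x)$ for the product along a word, with the first letter on the right. Let $z=sz^0$ and $\lambda=(\rho_+\rho_-)^{1/2}=\Lambda^\zeta$.

We define a map $\mathcal R$ on tuples in two steps. First replace $N_a$ by $N(\sigma a)$. Then apply the diagonal conjugation that multiplies the upper right entries by $(\rho_+/\rho_-)^{1/2}$.

For a positive tuple, $\log\|N(\mathbf x)\|$ differs by $O(1)$ from an ergodic sum of a continuous function. Also $|\sigma\mathbf x|/|\mathbf x|\to\Lambda$ along long admissible words. Unique ergodicity therefore gives

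$$\Gamma(\mathcal R\mathbf N)=\Lambda\,\Gamma(\mathbf N).\tag{A.3}$$

We use coordinates $(p,q)=(p,q^-,q^+)$ defined by

$$N_a^{++}=e^{(z_a+p_a)/2},\qquad N_a^{+-}=e^{z_a/2}q_a^-,\qquad N_a^{-+}=e^{-z_a/2}q_a^+.$$

Since $Mz=z$, the origin is a fixed point of $\mathcal R$. Multiplying out, we find that near the origin $\mathcal R$ acts by

$$p\mapsto Mp+O(|q|^2),\qquad q^\pm\mapsto\frac\lambda{\rho_\pm}R_\pm q^\pm+O\big(|q|(|p|+|q|)\big).\tag{A.4}$$

Let $L=\operatorname{diag}(M/\Lambda,R_-/\rho_-,R_+/\rho_+)$. Its powers converge to the projection $L^\infty$ onto the three Perron directions.

These definitions extend holomorphically to complex $s$ near any real value, because the Perron eigenvalues remain simple and dominant. There we still have $|\lambda|^2>\Lambda$. The next lemma is a version of Poincaré's construction at a repelling fixed point.

LEMMA A.1. *If $(\Lambda^jp_j,\lambda^jq_j)\to y=(p,q)$, then $\mathcal R^j(p_j,q_j)$ converges to a tuple $\mathcal N_s(y)$ that depends only on $s$ and $L^\infty y$. This tuple is holomorphic in $(s,y)$, and*

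$$\mathcal N_s(\Lambda p,\lambda q)=\mathcal R\mathcal N_s(p,q).\tag{A.5}$$

*If $s$ and $y$ are real and $q$ has positive coordinates, then the matrices of $\mathcal N_s(y)$ are positive.*

PROOF. Suppose first that $y$ is small. Let $y_{j,k}$ be the coordinates after $j-k$ steps, with the $p$ part multiplied by $\Lambda^k$ and the $q$ part by $\lambda^k$. By (A.4),

$$y_{j,k-1}=Ly_{j,k}+Q_k(y_{j,k}).$$

Here $Q_k$ is holomorphic on a fixed ball and satisfies $|Q_k(x)|\le C\vartheta^k|x|^2$, where

$$\vartheta=\max(\Lambda|\lambda|^{-2},\Lambda^{-1},|\lambda|^{-1})<1.$$

Thus

$$y_{j,k}=L^{j-k}y_{j,j}+\sum_{i=k+1}^jL^{i-1-k}Q_i(y_{j,i}).$$

Downward induction on $k$ shows that, for large $j$, all the $y_{j,k}$ lie in a small ball.

The limiting system is

$$y_k=L^\infty y+\sum_{i>k}L^{i-1-k}Q_i(y_i)\qquad(k\ge0).$$

Its right side is a contraction, with constant $1/2$, on a small ball of bounded sequences. It therefore has a unique solution there, which is holomorphic in $(s,y)$. Put $d_k=\limsup_j|y_{j,k}-y_k|$. Comparing the two systems and using the summability of $\vartheta^i$, we get $\sup_kd_k\le\frac12\sup_kd_k$. Hence $y_{j,0}\to y_0$.

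For general $y$, apply this to the first $j-k$ steps, with $k$ large and fixed. The remaining map $\mathcal R^k$ is polynomial in the entries. This proves convergence, holomorphy and (A.5).

For positivity we may assume, by (A.5), that $y$ is small. Since $y_k\to L^\infty y$, the $q$ part of $y_k$ is positive for large $k$. The corresponding matrices are positive, and $\mathcal R$ preserves positivity. $\square$

PROOF OF THEOREM 4. Let $v,v_-,v_+$ be positive right Perron vectors of $M,R_-,R_+$, chosen analytically in $s$, with $f\cdot v=1$. Put

$$G_s(\delta,\varepsilon)=\Gamma\big(\mathcal N_s(\delta v,\varepsilon v_-,\varepsilon v_+)\big),\qquad \mathcal D=\{(\delta,\varepsilon)\ne(0,0):\varepsilon\ge0\}.$$

For $\varepsilon>0$ the tuple is positive. For $\varepsilon=0$ it is diagonal, with entries $e^{\pm(z_a+\delta v_a)/2}$, and $f\cdot(z+\delta v)=\delta$. It is therefore uniformly hyperbolic throughout $\mathcal D$. By Ruelle's theorem, $G$ is real analytic on $\mathbb R\times\mathcal D$. By (A.3) and (A.5),

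$$G_s(\Lambda\delta,\lambda\varepsilon)=\Lambda G_s(\delta,\varepsilon).\tag{A.6}$$

*Proof of* (i). By (10), the transfer matrices at $(\beta_c+t,\theta)$ have coordinates

$$p=t\dot z(\beta_c)+O(t^2+\theta^2),\qquad q=\theta\big(q^0+O(|t|+\theta^2)\big),$$

where $q^0$ is positive. After a constant diagonal conjugation, we may assume that the Perron projection of $q^0$ is $c_0(v_-,v_+)$ with $c_0>0$. The Perron projection of $\dot z(\beta_c)$ is $mv$. Lemma A.1 and (A.3) now give

$$\Lambda^j\gamma(\beta_c+\Lambda^{-j}\delta,\lambda^{-j}\varepsilon)\to G_s(m\delta,c_0\varepsilon).\tag{A.7}$$

The tuples converge locally uniformly for complex $(\delta,\varepsilon)$, and $\Gamma$ is analytic near their limits on $\mathcal D$. Hence (A.7) holds with all derivatives, uniformly on compact subsets of $\mathcal D$.

Given small $(t,\theta)$, choose $j$ so that $(\Lambda^jt,\lambda^j\theta)$ lies in a fixed compact subset of $\mathcal D$. We obtain

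$$|\partial_\beta^r\gamma(\beta_c+t,\theta)|\le C_r\big(|t|+\theta^{1/\zeta}\big)^{1-r}\qquad(r\ge1).\tag{A.8}$$

By interpolation, the $C^\nu$ norm of $\gamma(\cdot,\theta)$ near $\beta_c$ is $O(\theta^{(1-\nu)/\zeta})$ for $\nu\ge1$. This is integrable when $\nu<1+\zeta$, so $F\in C^\nu$ for such $\nu$.

For $r>1+\zeta$ and $\delta\ne0$, define

$$\Phi_{r,s}(\delta)=\int_0^\infty\partial_\delta^rG_s(\delta,\varepsilon)\,d\varepsilon.$$

By (A.6) the integral converges, and $\Phi_{r,s}(\Lambda\delta)=\Lambda^{1+\zeta-r}\Phi_{r,s}(\delta)$.

Write $t=\Lambda^{-j}\delta$ with $1\le|\delta|\le\Lambda$, and substitute $\theta=\lambda^{-j}\varepsilon$ in the $r$th derivative of (2). Formula (A.7), with the dominating function from (A.8), gives

$$F^{(r)}(\beta_c+t)=\frac{m^r}{2\pi c_0}\Phi_{r,s}(mt)+o(|t|^{1+\zeta-r}).$$

This proves (i).

*Proof of* (ii). Let $\mathcal E$ be the set of $s$ for which $\Phi_{r,s}$ vanishes identically on one of the two half-lines. This property does not depend on the choice of $r>1+\zeta$. Indeed, $\Phi_{r+1,s}=\Phi_{r,s}'$, and $\Phi_{r,s}$ tends to zero at infinity.

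Each function $\log P_\pm(\sigma^ja)$ is convex in $s$, and hence so is $\zeta$. For $r\ge3$, the set $I_r=\{s:\zeta<r-1\}$ is thus an open interval containing zero. These intervals exhaust $\mathbb R$. By (A.6),

$$\Phi_{r,s}(\delta)=\int_0^1\partial_\delta^rG_s(\delta,\varepsilon)\,d\varepsilon+\sum_{i\ge0}(\lambda\Lambda^{1-r})^i\int_1^\lambda(\partial_\delta^rG_s)(\Lambda^{-i}\delta,\varepsilon)\,d\varepsilon.$$

All the arguments lie in one compact subset of $\mathcal D$, and $\lambda\Lambda^{1-r}<1$ on $I_r$. The series therefore converges uniformly for complex $s$ near any point of $I_r$. Hence $s\mapsto\Phi_{r,s}(\pm1)$ is real analytic on $I_r$.

At $s=0$ we have $R_\pm=M$, and we may take $v_\pm=v$. Let

$$B=\begin{pmatrix}\delta/2&\varepsilon\\ \varepsilon&-\delta/2\end{pmatrix}.$$

The map $\mathcal R^j$ sends the tuple $(\exp(\Lambda^{-j}v_aB))_a$ to $(\exp(v_aB))_a$. Lemma A.1 then gives $G_0(\delta,\varepsilon)=(\delta^2/4+\varepsilon^2)^{1/2}$. Consequently,

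$$\Phi_{r,0}(\delta)=-\tfrac18\,\partial_\delta^r(\delta^2\log|\delta|)\ne0.$$

It follows that $0\notin\mathcal E$ and that $\mathcal E$ has no accumulation point in any $I_r$. Thus $\mathcal E$ is locally finite.

Finally, let $s\notin\mathcal E$ and $\nu>1+\zeta$, and choose an integer $r\ge\nu$. By (i), there are $t_j\downarrow0$ such that $F^{(r)}$ has constant sign and modulus at least $ct_j^{1+\zeta-r}$ on $[\beta_c+t_j,\beta_c+(1+c)t_j]$. The $r$th finite difference of $F$ across this interval has modulus at least $ct_j^{1+\zeta}$. For a function in $C^\nu$ it would be $O(t_j^\nu)$. Hence $F\notin C^\nu$. $\square$
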